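# Toeplitz algebras of arbitrary Artin monoids: exactness, ideals and boundary quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Crisp and Laca determined the ideals of the Toeplitz algebra of a right-angled Artin group with trivial centre. We determine the ideals for every Artin group. The main step is a proof that the Toeplitz algebra of every Artin monoid is exact, although exactness of Artin groups is not known in general. We also prove that every Artin group is quasi-lattice ordered, and we compute the order of the unit class of the boundary quotient in the irreducible non-spherical case, without assuming the Baum–Connes conjecture.

## 1. Introduction

Let $(m_{st})$ be a Coxeter matrix on a nonempty countable set $S$, with Coxeter group $W$, Artin group $A$ and Artin monoid $P$. By Paris [Pa], $P\subset A$. Write $x\le y$ if $x^{-1}y\in P$. The letter $\ell$ denotes length in $P$ or in a Coxeter group, and also the length homomorphism $A\to\mathbb Z$. A subset of $S$ is *spherical* if it generates a finite subgroup of $W$.

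The Toeplitz algebra $\mathcal T(P)$ is generated by the isometries $V_p\delta_x=\delta_{px}$ of $\ell^2(P)$. Let $\partial\mathcal T(P)=C(\partial\Omega)\rtimes_rA$ be its boundary quotient, $\mathcal J$ the kernel of the quotient map, and $\mathcal K$ the compact operators.

### Previously known results

**Ideals.** For right-angled $A$ with trivial centre, Crisp and Laca [CL2] found all ideals of $\mathcal T(P)$ and proved that $\partial\mathcal T(P)$ is purely infinite and simple. Eilers, Li and Ruiz [ELR] treated all right-angled monoids. Beyond this case, the best result is due to Li [Li3], building on Li–Omland–Spielberg [LOS]. It concerns connected Coxeter diagrams, which fall into five types.

| Type | Connected diagram $S$ | Result of [Li3] |
|---|---|---|
| 1 | one vertex | $\mathcal J=\mathcal K$ |
| 2 | spherical, at least two vertices | $\mathcal K$ is the only nontrivial ideal of $\mathcal J$ |
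| 3 | finite, not spherical | $\mathcal J=\mathcal K$ is the only nontrivial ideal of $\mathcal T(P)$, and the quotient is purely infinite |
| 4 | infinite, all finite subsets spherical | $\mathcal J$ is purely infinite and simple |
| 5 | any other infinite diagram | $\mathcal T(P)$ is purely infinite and simple |

In types 1, 2 and 4 one has $\partial\mathcal T(P)=C^*_r(A)$.

For a general diagram, $\mathcal T(P)$ is the minimal tensor product of the algebras of the components. Without an exactness hypothesis, a minimal tensor product can have ideals that do not come from its factors. The amenability argument of [CL2] is unavailable, because only the right-angled Artin monoids are Nica amenable [LL].

**Exactness.** The algebra $\mathcal T(P)$ is exact whenever the group $A$ is exact. This is known for special classes, including spherical type, FC type, two-dimensional hyperbolic type and, most recently, almost large type. See [BCGO] and its references.

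**Order structure.** The pair $(A,P)$ is quasi-lattice ordered for spherical types and their graph products [CL1]. The general case is recorded as open in [LL].

**K-theory.** The paper [CL2] ends by conjecturing an Euler characteristic formula for the order of $[1]\in K_0(\partial\mathcal T(P))$. Ivanov [Iv] computed the K-theory in the right-angled case. For general $P$, Li [Li2] computed $K_*(\mathcal T(P))$ assuming the Baum–Connes conjecture with coefficients for $A$.

### New results

**Theorem A.** *For every Coxeter matrix, $\mathcal T(P)$ is exact and $(A,P)$ is quasi-lattice ordered. If $S$ is finite, the Cayley graph of $P$ has Yu's property A.*

**Theorem B.** *Let $S_\lambda$, $\lambda\in\Lambda$, be the components of an arbitrary Coxeter diagram, with monoids $P_\lambda$. There is a homeomorphism*
$$\operatorname{Prim}\mathcal T(P)\cong\prod_{\lambda\in\Lambda}\operatorname{Prim}\mathcal T(P_\lambda).$$
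*The ideals of the factors are as follows.*

- *In types 1 and 2 they are $0$, $\mathcal K$ and $\mathcal J_O$ for open $O\subset\mathbb T$. Here $\mathbb T$ is the dual of the centre of $A_\lambda$, and $\mathcal J_O$ is the preimage of $C_0(O)C^*_r(A_\lambda)$.*
- *In types 3 and 4 the only nontrivial ideal is $\mathcal J$. In type 5 there is none.*

*In particular:*

1. *Suppose all components have type 3 or 5, and let $\Lambda_f$ index the finite ones. The ideals of $\mathcal T(P)$ correspond bijectively to the families $\mathcal F$ of finite subsets of $\Lambda_f$ that are closed under finite supersets. The ideal corresponding to $\mathcal F$ is generated by the projections $\prod_{\lambda\in F}\prod_{s\in S_\lambda}(1-V_sV_s^*)$, $F\in\mathcal F$.*
2. *$\partial\mathcal T(P)$ is simple if and only if no component is spherical. In that case it is purely infinite if and only if some component has type 3 or 5.*

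For right-angled groups with trivial centre, (1) and (2) are the ideal theorem and the simplicity theorem of [CL2].

**Theorem C.** *If $S$ is finite, $[1]$ has infinite order in $K_0(\mathcal T(P))$. If $S$ is also connected and not spherical, then $[1]\in K_0(\partial\mathcal T(P))$ generates a copy of $\mathbb Z/\chi\mathbb Z$, where*
$$\chi=\sum_{X\subset S\text{ spherical}}(-1)^{|X|}.$$

We make no claim about exactness of the group $A$ itself.

**Method.** We let $A$ act on sequences in a pro-unipotent Kac–Moody group. Differentials then attach a subspace to each element of $P$, and the shift of sequences measures Garside length on these subspaces. A linear algebra argument uses this to cut sets of diameter $D$ into pieces of diameter $D/2$ at cost $O(D^{-1/4}\log D)$. These costs are summable over dyadic $D$, which gives property A.

Our action is a commutative relative of the braid symmetries of bosonic extensions [KKOP]. Detecting normal forms through a filtration goes back to Krammer [Kr] and Brav–Thomas [BT].

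Until the end of Section 5, $S$ is finite unless stated otherwise.

## 2. An action on sequences

### Unfolding

We use the unfolding construction of Lusztig, Mühlherr, Crisp and Paris, in the form underlying the fusion-category construction of Heng and Licata. Put
$$I=\prod_{e=\{s,t\},\ s\ne t,\ m_e<\infty}\{1,\dots,m_e-1\},\qquad c=|I|.$$
Define a symmetric generalised Cartan matrix on $S\times I$. Its off-diagonal entry at $(s,i),(t,j)$ is:

- $-1$ if $s\neq t$, $m_{st}<\infty$, and $i,j$ differ only in coordinate $\{s,t\}$, by $\pm1$;
- $-2$ if $m_{st}=\infty$ and $i=j$;
- $0$ otherwise.

Let $\widetilde W$ be its Weyl group, and let $\varphi(s)$ be the product of the commuting reflections $(s,i)$, $i\in I$. If $m_{st}=m<\infty$, the diagram on $\{s,t\}\times I$ is a union of copies of $A_{m-1}$, and $\varphi(s)\varphi(t)$ is a Coxeter element in each. So $\varphi$ extends to a homomorphism $W\to\widetilde W$.

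The map $\alpha_{s,i}\mapsto\prod_e\sin(\pi i_e/m_e)\,\alpha_s$ intertwines $\varphi$ with the geometric representation of $W$, and it preserves signs of roots. Hence:

$$(s,i)\text{ is a left (right) descent of }\varphi(w)\iff s\text{ is a left (right) descent of }w.\tag{1}$$

It follows by induction that $\ell(\varphi(w))=c\,\ell(w)$.

### The action

Let $\mathfrak g$ be the complex Kac–Moody algebra of this matrix. We use the following standard facts [Ku]. The automorphisms
$$r_a=e^{\operatorname{ad}e_a}e^{-\operatorname{ad}f_a}e^{\operatorname{ad}e_a}\qquad(a\in S\times I)$$
satisfy the braid relations and commute with the Chevalley involution $\omega$. Reduced words therefore define automorphisms $r_w$ for $w\in\widetilde W$, and $r_w\mathfrak g_\beta=\mathfrak g_{w\beta}$.

Let $U$ be the pro-unipotent group with Lie algebra $\prod_{\beta>0}\mathfrak g_\beta$. Let $\mathcal O(U)$ be its ring of polynomial functions, and put $x_a(t)=\exp(te_a)$. The subgroups $x_a(\mathbb C)$ generate every finite-dimensional algebraic quotient of $U$. Thus:

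$$\text{a function in }\mathcal O(U)\text{ that is right-invariant under every }x_a(\mathbb C)\text{ is constant.}\tag{2}$$

For $w\in\widetilde W$ let $\operatorname{Inv}(w)=\{\beta>0:w^{-1}\beta<0\}$. Let $U_w$ be the subgroup given by these roots, and $U^w$ the closed subgroup given by all other positive roots. Then $\dim U_w=\ell(w)$.

Solving height by height shows that both multiplication maps $U_w\times U^w\to U$ and $U^w\times U_w\to U$ are polynomial isomorphisms. Write $u=p_w(u)q_w(u)$ for the first factorisation. We have group isomorphisms
$$r_w^{-1}:U^w\to U^{w^{-1}},\qquad \omega r_w^{-1}:U_w\to U_{w^{-1}}.$$
Therefore the formula
$$\sigma_w(u)_n=r_w^{-1}\big(q_w(u_n)\big)\cdot\omega r_w^{-1}\big(p_w(u_{n+1})\big)\tag{3}$$
defines a polynomial automorphism $\sigma_w$ of $U^{\mathbb Z}$.

**Lemma 2.1.** *If $a$ is a simple reflection and $\ell(wa)>\ell(w)$, then $\sigma_{wa}=\sigma_a\circ\sigma_w$.*

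*Proof.* We have $\operatorname{Inv}(wa)=\operatorname{Inv}(w)\sqcup\{w\alpha_a\}$. Write $q_w(u_n)=r_w(x_a(t_n))\,v_n$ with $v_n\in U^{wa}$. Then
$$p_{wa}(u_n)=p_w(u_n)\,r_w(x_a(t_n)),\qquad q_{wa}(u_n)=v_n,$$
and
$$\sigma_w(u)_n=x_a(t_n)\cdot r_w^{-1}(v_n)\cdot\omega r_w^{-1}(p_w(u_{n+1})).$$
The last two factors lie in $U^a$. Applying (3) for $a$ gives
$$\sigma_a\sigma_w(u)_n=r_{wa}^{-1}(v_n)\cdot\omega r_{wa}^{-1}(p_w(u_{n+1}))\cdot\omega r_a^{-1}(x_a(t_{n+1}))=\sigma_{wa}(u)_n.\qquad\square$$

Let $R=\bigotimes_{n\in\mathbb Z}\mathcal O(U)$ be the ring of polynomial functions on $U^{\mathbb Z}$. Call an element of $P$ *simple* if it is represented by a reduced word. Simple elements correspond bijectively to elements of $W$. By Lemma 2.1 there is a homomorphism
$$T:A\to\operatorname{Aut}R,\qquad T_wf=f\circ\sigma_{\varphi(w)}\quad(w\text{ simple}).$$
It commutes with the shift $\tau$, which sends a function of $u_n$ to the same function of $u_{n+1}$.

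Let $B\subset R$ consist of the functions of $(u_n)_{n<0}$, and put $B_g=T_g(B)$ for $g\in A$. Then $\tau B=B\otimes\mathcal O(U)$. For simple $w$,
$$B_w=B\otimes\mathcal O(U)^{U^{\varphi(w)}},\qquad T_w^{-1}(\tau B)=B\otimes\mathcal O(U)^{U_{\varphi(w)^{-1}}},\tag{4}$$
where the outer superscripts denote right invariants.

To see this, put $u'=\sigma_{\varphi(w)}(u)$. By (3), knowing $(u'_n)_{n<0}$ is equivalent to knowing $(u_n)_{n<0}$ and $p_{\varphi(w)}(u_0)$. Likewise, knowing $(u_n)_{n\le0}$ is equivalent to knowing $(u'_n)_{n<0}$ and the left factor of $u'_0$ in (3).

In particular, $B\subsetneq B_w\subset\tau B$ for simple $w\neq1$.

## 3. Normal forms and the quasi-lattice order

Call $a,b\in P$ *coprime* if they have no nontrivial common left divisor. A factorisation $b=b_1\cdots b_l$ into nontrivial simple elements is *normal* if every left descent of $b_{i+1}$ is a right descent of $b_i$. Every $b\in P$ has a normal factorisation: repeatedly split off a simple left divisor of maximal length.

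**Proposition 3.1.** *Let $a,b$ be coprime and let $b=b_1\cdots b_l$ be normal. Then*
$$B_b\cap\tau^mB_a=B_{b_1\cdots b_m}\qquad(0\le m\le l).$$
*Consequently, for $m\geq 0$, we have $B_b\subset\tau^mB_a$ if and only if $m\ge l$.*

*Proof.* Let $v,w$ be simple. If they have no common left descent, then by (1) each simple root subgroup lies in $U^{\varphi(v)}$ or in $U^{\varphi(w)}$. By (2) and (4),
$$B_v\cap B_w=B.\tag{5}$$
If instead $vw$ is a normal factorisation, each simple root subgroup lies in $U^{\varphi(w)}$ or in $U_{\varphi(v)^{-1}}$. Hence $B_w\cap T_v^{-1}(\tau B)=B$, that is,
$$B_{vw}\cap\tau B=B_v.\tag{6}$$

Take a normal factorisation $a=a_1\cdots a_k$ and put $n=k+l$. Define
$$C_i=\tau^{i-k}B_{a_1\cdots a_{k-i}}\quad(0\le i\le k),\qquad C_{k+j}=B_{b_1\cdots b_j}\quad(0\le j\le l).$$
Then $C_i\subset C_{i+1}\subset\tau C_i$, and
$$C_{i+2}\cap\tau C_i=C_{i+1}.$$
For $i=k-1$ this identity is (5). For every other $i$ it is a translate of (6).

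Downward induction gives $C_n\cap\tau C_i=C_{i+1}$ for $i<n$. Indeed, this holds for $i=n-1$, and for smaller $i$ the left side is contained in $C_n\cap\tau C_{i+1}=C_{i+2}$.

Upward induction now gives $C_n\cap\tau^iC_0=C_i$. Indeed, since $C_n\subset\tau C_n$,
$$C_n\cap\tau^{i+1}C_0=C_n\cap\tau(C_n\cap\tau^iC_0)=C_n\cap\tau C_i=C_{i+1}.$$
Take $i=k+m$. $\square$

**Corollary 3.2.** *$(A,P)$ is quasi-lattice ordered, for finite or infinite $S$.*

*Proof.* We show that an expression $g=a^{-1}b$ with $a,b$ coprime is unique. Any equality in $A$ already holds in an Artin group on a finite subset of $S$, so assume $S$ is finite.

Apply $T_b^{-1}$ to Proposition 3.1. This shows that $l$ is the least $m\ge0$ with $B\subset\tau^mB_{g^{-1}}$. If $l\geq1$, it also gives
$$B\cap\tau^{l-1}B_{g^{-1}}=T_{b_l}^{-1}(B).$$
By (4), the right side determines $U_{\varphi(b_l)^{-1}}$, as the common level set through $1$ of its invariants. This subgroup determines an inversion set, and hence $b_l$. So $g$ determines $l$ and $b_l$. Replacing $g$ by $gb_l^{-1}$ and inducting on $l$ proves uniqueness.

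By reversing words, an expression $xy^{-1}$ in which $x,y\in P$ have no nontrivial common right divisor is also unique. Suppose $g,h\in A$ have a common upper bound, and let $g^{-1}h=x_0y_0^{-1}$ be this unique expression. If $gx=hy$ with $x,y\in P$, cancelling common right divisors gives $x\in x_0P$. Thus $gx_0$ is the least upper bound. $\square$

### Linearisation

Let $K$ be the fraction field of $R$, and let $E$ be the $K$-vector space of Kähler differentials of $K/\mathbb C$. The automorphism $\theta=\tau^{-1}$ acts semilinearly on $E$. For $x\in P$ put
$$L_x=\operatorname{span}_K\{df:f\in B_x\}.$$
By (4),
$$\theta L_{xs}\subset L_x\subset L_{xs},\qquad\dim_K L_{xs}/L_x=c\qquad(s\in S).\tag{7}$$

For $\theta$-invariant subspaces $M,M'$, let $\delta(M,M')$ be the least $m\ge0$ with $\theta^mM\subset M'$ and $\theta^mM'\subset M$. This satisfies the triangle inequality.

Give $P$ the metric $d$ of the graph with edges $\{x,xs\}$. By (7), $\delta(L_x,L_y)\le d(x,y)$.

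**Corollary 3.3.** *Suppose $x=za$ and $y=zb$ with $a,b$ coprime. If $\delta(L_x,L_y)\le m$, then $a$ and $b$ are products of at most $m$ simple elements.*

*Proof.* The ring $B$ is generated by some of the variables of the polynomial ring $R$, and we are in characteristic zero. So for $f\in R$ we have $df\in L_1$ if and only if $f\in B$. Translating, $\theta^mL_y\subset L_x$ implies $B_y\subset\tau^mB_x$. Hence $B_b\subset\tau^mB_a$, and Proposition 3.1 applies. The argument for $a$ is symmetric. $\square$

## 4. Three lemmas

The first lemma is a quantitative form of the triangular reduction used for linear groups in [GTY]. Its bounds do not depend on the dimension of the ambient space.

**Lemma 4.1.** *Let $\theta$ be a nilpotent endomorphism of a finite-dimensional vector space $E_0$ over an infinite field, semilinear with respect to a field automorphism. Let $\mathcal M$ be a finite family of invariant subspaces of dimension at most $n$, and let $k,r\ge1$ be integers. The members of $\mathcal M$ can be labelled so that:*

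- *(a) members with the same label have $\delta$-distance at most $kr+\lceil2n/k\rceil$;*
- *(b) a subfamily of $\delta$-diameter at most $r$ carries at most $(n+1)^k$ labels.*

*Proof.* Put $j=\lceil2n/k\rceil$. Let $N=M+M'$ with $M,M'\in\mathcal M$. The numbers
$$\dim(\theta^iN\cap\ker\theta)=\dim\theta^iN-\dim\theta^{i+1}N$$
are nonincreasing in $i$ and have sum at most $2n$. So $\dim(\theta^jN\cap\ker\theta)\le k$. Since the field is infinite, there are linear functionals $f_1,\dots,f_k$ that are jointly injective on each of these finitely many subspaces.

Define invariant subspaces $E_0\supset E_1\supset\dots\supset E_k$ by
$$E_i=\{v:f_h(\theta^pv)=0\text{ for all }h\le i,\ p\ge0\}.$$
Then
$$\theta^j\big(E_k\cap(M+M')\big)=0.\tag{8}$$
Otherwise the last nonzero iterate of some vector would lie in $\theta^jN\cap\ker\theta$ and be killed by every $f_h$.

On $E_i/E_{i+1}$ the kernel of $\theta$ has dimension at most one, because $f_{i+1}$ is injective on it. An invariant subspace of $E_i/E_{i+1}$ of dimension $p$ therefore equals $\ker\theta^p$, so it is determined by its dimension. For $0\le i<k$, let $\mu_i(M)\in\{0,\dots,n\}$ be the dimension of the image of $M\cap E_i$ in $E_i/E_{i+1}$.

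Label $M$ by the subspace
$$\Gamma(M)=E_k+\sum_{i=0}^{k-1}\theta^{(k-i)r}(M\cap E_i).$$
If $\Gamma(M)=\Gamma(M')$, then $\theta^{kr}M\subset M'+E_k$. By (8), $\theta^{kr+j}M\subset M'$. By symmetry this proves (a).

For (b), it suffices to show that $\Gamma(M)=\Gamma(M')$ whenever $\delta(M,M')\le r$ and $\mu_i(M)=\mu_i(M')$ for all $i$. Given $v\in M\cap E_i$, choose $v'\in M'\cap E_i$ with $v-v'\in E_{i+1}$. Then $\theta^r(v-v')\in M'\cap E_{i+1}$, so
$$\theta^{(k-i)r}v=\theta^{(k-i)r}v'+\theta^{(k-i-1)r}\,\theta^r(v-v')\in\Gamma(M').$$
Thus $\Gamma(M)\subset\Gamma(M')$, and symmetry gives equality. $\square$

A random partition of a finite set $Y\subset P$ has *cost* at most $\varepsilon$ if each pair of adjacent points of $Y$ is separated with probability at most $\varepsilon$. The next lemma is the standard random partition argument of [CKR].

**Lemma 4.2.** *Let $\rho\geq1$ be an integer. Suppose $Y$ is labelled so that every ball of radius $\rho+1$ in $(Y,d)$ carries at most $N$ labels. Then $Y$ has a random partition of cost at most $2(\log N)/\rho$, each piece of which lies in the $\rho$-neighbourhood of a single label class.*

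*Proof.* Let $\mathcal L(x,t)$ be the set of labels in the ball of radius $t$ about $x$. Choose uniformly and independently a number $t\in\{1,\dots,\rho\}$ and an ordering of the labels. Group the points $x$ according to the first element of $\mathcal L(x,t)$.

Adjacent points $x,y$ stay together if the first element of $\mathcal L(x,t+1)$ belongs to $\mathcal L(x,t-1)$. So they are separated with probability at most
$$\frac1\rho\sum_{t=1}^\rho\Big(1-\frac{|\mathcal L(x,t-1)|}{|\mathcal L(x,t+1)|}\Big)\le\frac1\rho\sum_{t=1}^\rho\log\frac{|\mathcal L(x,t+1)|}{|\mathcal L(x,t-1)|}\le\frac{2\log N}\rho.\qquad\square$$

**Lemma 4.3.** *There is a constant $\kappa$ with the following property. For $x\in P$ and $D\in\mathbb N$, the ball of radius $D$ about $x$ has a common left divisor $z$ with $\ell(z^{-1}x)\le\kappa D$.*

*Proof.* Dehornoy, Dyer and Hohlweg [DDH] proved that $P$ has a finite Garside family. After reversing words, this gives a finite set $G\supset S\cup\{1\}$ that is closed under left divisors and under least common left multiples, when these exist. Let $\kappa=\max_G\ell$.

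Each $x\in P$ has a greatest right divisor $h(x)$ in $G$. Write $x=\pi(x)h(x)$. For $s\in S$ we have $h(xs)=h's$ with $h'\in G$, and $x=\pi(xs)h'$. Thus $h'$ right-divides $h(x)$, which gives
$$\pi(x)\le\pi(xs)\le x.$$
So $\pi$ preserves the order, and $\pi(x)\le y$ whenever $d(x,y)\le1$. By induction, $\pi^D(x)\le y$ whenever $d(x,y)\le D$. Take $z=\pi^D(x)$. $\square$

## 5. Property A and exactness

Write $\bar x$ for the image of $x\in P$ in $W$.

**Proposition 5.1.** *Fix $\nu\in\mathbb N$. Let $D\geq4$ be an integer. Let $Y\subset P$ be connected and of diameter at most $D$, with image of size at most $\nu$ in $W$. Then $Y$ has a random partition into sets of diameter at most $D/2$, of cost $O(D^{-1/4}\log D)$. The implied constant depends only on $\nu$ and the Coxeter matrix.*

*Proof.* **Step 1: pieces of small $\delta$-diameter.** Fix $y_0\in Y$ and take $z$ from Lemma 4.3 for the ball of radius $D$ about $y_0$. By (7), the spaces $L_y/L_z$, $y\in Y$, have dimension at most $n=c(\kappa+1)D$, and $\theta$ is nilpotent on their sum. Passing to the quotient by $L_z$ does not change $\delta$.

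Put
$$k=\lceil D^{1/4}\rceil,\qquad\rho=\lceil D^{1/2}\rceil,\qquad r=2\rho+2.$$
Label $Y$ by Lemma 4.1. Since $\delta\le d$, each ball of radius $\rho+1$ carries at most $(n+1)^k$ labels. Lemma 4.2 gives a random partition of cost at most
$$2k\log(n+1)/\rho=O(D^{-1/4}\log D).$$
Its pieces have $\delta$-diameter at most
$$m=kr+\lceil2n/k\rceil+2\rho=O(D^{3/4}).$$

**Step 2: these pieces have few points.** For $y\in Y$, a positive word for $z^{-1}y$ describes a gallery from $\bar z$ to $\bar y$ in the Tits cone of $W$. The set $H(y)$ of walls that it crosses does not depend on the word, since the two sides of a braid relation cross the same walls.

If $y,ys\in Y$, then $H(y)$ and $H(ys)$ differ at most by a wall of the chamber $\bar y$. Since $Y$ is connected, $H=\bigcup_{y\in Y}H(y)$ therefore has at most $\kappa D+\nu|S|$ elements.

Let $Q$ be the set of chambers separated from $\bar z$ only by walls in $H$. Distinct elements of $Q$ lie in distinct regions of the hyperplane arrangement $H$ in $\mathbb R^S$. Hence
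$$|Q|\le(|H|+1)^{|S|}.$$
Moreover, $\bar p\in Q$ whenever $z\le p\le y$ for some $y\in Y$.

Let $x,y$ lie in one piece from Step 1. Write $x=z'a$ and $y=z'b$ with $z\le z'$ and $a,b$ coprime. By Corollary 3.3 there is a sequence
$$x=p_0\ge p_1\ge\dots\ge p_m=z'\le p_{m+1}\le\dots\le p_{2m}=y$$
in which consecutive terms differ by simple elements, possibly trivial. A simple element is determined by its image in $W$. So $y$ is determined by $x$ and $(\bar p_1,\dots,\bar p_{2m})\in Q^{2m}$. Each piece therefore has at most
$$|Q|^{2m}=\exp\big(O(D^{3/4}\log D)\big)$$
points.

**Step 3: pieces of small diameter.** On each piece, apply Lemma 4.2 with all labels distinct and with $\lfloor D/4\rfloor$ in place of $\rho$. The new pieces have diameter at most $D/2$. By Step 2, the additional cost is $O(D^{-1/4}\log D)$. $\square$

### Proof of Theorem A

The quasi-lattice assertion is Corollary 3.2. Let $S$ be finite and fix $\varepsilon>0$.

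The group $W$ has property A [DJ]. Thus there are nonempty finite sets $F_w\subset W\times\mathbb N$, supported at uniformly bounded distance from $w$, such that
$$|F_w\triangle F_{ws}|\le\varepsilon|F_w\cup F_{ws}|\qquad(s\in S).$$
Let $Y\subset P$ be any finite set. Order $\bigcup_{y\in Y}F_{\bar y}$ uniformly at random, and group the points $y$ according to the first element of $F_{\bar y}$. This partition has cost at most $\varepsilon$. Each piece has image of size at most $\nu$ in $W$, where $\nu$ does not depend on $Y$.

Choose $j_0\ge2$ so that the costs in Proposition 5.1 for this $\nu$ and $D=2^j$, $j>j_0$, sum to at most $\varepsilon$. Choose $J>j_0$ with $2^J\ge\operatorname{diam}Y$. Successively for $j=J,J-1,\dots,j_0+1$, split all pieces into connected components, which costs nothing, and apply Proposition 5.1 with $D=2^j$ to each component.

The result is a random partition of $Y$ of cost at most $2\varepsilon$, with pieces of diameter at most $2^{j_0}$. The number $j_0$ does not depend on $Y$.

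The probability that $x$ and $y$ lie in the same piece is a positive semidefinite kernel on $Y$. Let $Y$ exhaust $P$ and pass to a pointwise convergent subsequence. We obtain a positive semidefinite kernel on $P$ that equals $1$ on the diagonal, is at least $1-2\varepsilon$ on edges, and vanishes when $d(x,y)>2^{j_0}$.

For a connected graph of bounded degree, the existence of such kernels for every $\varepsilon$ is equivalent to property A, and to nuclearity of the uniform Roe algebra [BO, Theorem 5.5.7].

Reversing words identifies our graph with the graph whose edges are $\{x,sx\}$. On that graph each $V_s$ has propagation one. So $\mathcal T(P)$ is a subalgebra of a nuclear C\*-algebra, and is exact.

Now let $S$ be infinite. For finite $X\subset S$, the submonoid $P_X$ is closed under divisors and existing least common multiples. So every $x\in P$ has a greatest left divisor $x_X$ in $P_X$, and $(sx)_X=sx_X$ for $s\in X$. It follows that $P$ is the disjoint union of the sets $P_Xy$ with $y_X=1$. Therefore $C^*(V_s:s\in X)\cong\mathcal T(P_X)$. Exactness passes to closures of increasing unions, so $\mathcal T(P)$ is exact. $\square$

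## 6. Proof of Theorem B

### Connected diagrams

Types 3 and 5 are covered by [Li3], and type 1 is the classical Toeplitz algebra. The following two lemmas complete types 2 and 4. The first assembles known results on C\*-simplicity.

**Lemma 6.1.** *In type 2, the ideals of $C^*_r(A)$ are the distinct ideals $C_0(O)C^*_r(A)$, for open $O\subset\mathbb T$. In type 4, $C^*_r(A)$ is simple.*

*Proof.* In type 2, the centre $Z$ is generated by a positive power $\zeta$ of the Garside element $\Delta$. The group $A/Z$ is acylindrically hyperbolic [CW].

Suppose $gZ$ lies in a finite normal subgroup of $A/Z$, and let $s\in S$. Some $s^k$ with $k\geq1$ commutes with $g$ modulo $Z$. Since $\ell$ is injective on $Z$, we get $(gsg^{-1})^k=s^k$. Parabolic subgroups are closed under roots [CGGW], so $gsg^{-1}\in\langle s\rangle$, and hence $gsg^{-1}=s$. Thus $g\in Z$.

An acylindrically hyperbolic group without nontrivial finite normal subgroups is C\*-simple [DGO], so $A/Z$ is C\*-simple. By the averaging characterisation of Haagerup and Kennedy [Ha, Ke], for finite $F\subset A\setminus Z$ and $\varepsilon>0$ there are $h_1,\dots,h_n\in A$ with
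$$\Big\|\frac1n\sum_ih_igh_i^{-1}\Big\|<\varepsilon\qquad(g\in F)\tag{9}$$
on $\ell^2(A/Z)$. For nonnegative coefficients, the regular norm is at most the quasi-regular norm. So (9) also holds in $C^*_r(A)$. Consequently the conditional expectation $\Phi:C^*_r(A)\to C^*(Z)=C(\mathbb T)$ maps every ideal $\mathcal I$ into itself.

Write $\mathcal I\cap C(\mathbb T)=C_0(O)$, and let $x\in\mathcal I$. The subgroup $\ker\ell\times Z$ has index $\ell(\zeta)$, so for a fixed $s\in S$ we may write
$$x=\sum_{0\le j<\ell(\zeta)}s^jx_j,\qquad x_j\in C(\mathbb T,C^*_r(\ker\ell)).$$
The function $\Phi(x^*x)=\sum_j\operatorname{tr}(x_j^*x_j)$ vanishes outside $O$. Since the trace is faithful, so does every $x_j$. Hence $\mathcal I=C_0(O)C^*_r(A)$. Applying $\Phi$ shows that distinct open sets give distinct ideals.

In type 4, a finite set $F\subset A\setminus\{1\}$ lies in $A_X$ for some finite connected $X\subset S$. Choose a finite connected $X'\supsetneq X$. Then $A_X$ meets the centre of $A_{X'}$ trivially. Indeed, $A_X=P_XP_X^{-1}$, and $\Delta_{X'}^jb=a$ is impossible for $j>0$ and $a,b\in P_X$, since the two sides involve different letters. So (9) holds for $F$, with $h_i\in A_{X'}$. An ideal containing $x$ therefore contains $\operatorname{tr}(x^*x)1$, and $C^*_r(A)$ is simple. $\square$

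**Lemma 6.2.** *In types 2 and 4, every nonzero ideal $\mathcal I\ne\mathcal K$ of $\mathcal T(P)$ contains $\mathcal J$.*

*Proof.* The projection onto the cyclic vector $\delta_1$ is the strong limit of finite products $\prod_s(1-V_sV_s^*)$. So $\mathcal T(P)$ acts irreducibly, and $\mathcal I\cap\mathcal J\neq0$. By [Li3], it remains only to exclude $\mathcal I\cap\mathcal J=\mathcal K$ in type 2.

Suppose this equality holds. Since $\mathcal I\neq\mathcal K$, some positive $x\in\mathcal I$ has image of trace $t>0$ in $C^*_r(A)$. Checking on the spanning elements $V_aV_b^*$ shows that
$$\langle x\delta_y,\delta_y\rangle\to t\quad\text{uniformly for }y\in\Delta^nP,\text{ as }n\to\infty.$$
On the other hand, $e_n=1-V_{\Delta^{n+1}}V_{\Delta^{n+1}}^*$ lies in $\mathcal J$, so $xe_n$ is compact. For $s\in S$, the orthonormal vectors $\delta_{\Delta^ns^k}$, $k\geq0$, lie in the range of $e_n$, because $\Delta$ does not divide $s^k$. Hence $x\delta_{\Delta^ns^k}\to0$ as $k\to\infty$, for every $n$. This is a contradiction. $\square$

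### Arbitrary diagrams

We have $\mathcal T(P)=\bigotimes_\lambda\mathcal T(P_\lambda)$, and every factor is exact by Theorem A.

For separable C\*-algebras, one of which is exact, the primitive ideal space of the minimal tensor product is canonically the product of the primitive ideal spaces [BK, Propositions 2.16 and 2.17]. This proves the product formula for finite $\Lambda$.

For infinite $\Lambda$, every ideal is the closure of the union of its intersections with the finite tensor subproducts. These intersections are prime if the ideal is prime. Thus a primitive ideal is determined by its intersections with the individual factors. Every family of primitive ideals of the factors occurs, by taking a product of pure states. Finally, every ideal is generated by finite tensor products of ideals of factors, so the topology is the product topology.

In the situation of (1), the primitive ideal space is $\{0,\mathcal K\}^{\Lambda_f}$. For finite $F\subset\Lambda_f$, let $O_F$ be the set of points whose coordinates in $F$ are $0$. These sets form a basis. The ideal corresponding to $O_F$ is generated by the projection in (1), since $\prod_{s\in S_\lambda}(1-V_sV_s^*)$ generates $\mathcal K$ in $\mathcal T(P_\lambda)$. Testing at the point that is $0$ exactly on $F$ shows that $O_F\subset\bigcup_iO_{F_i}$ if and only if some $F_i\subset F$. This proves (1).

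For (2), the boundary spectrum is the product of the boundary spectra of the components, as in [CL2, §§6–7]. Hence $\partial\mathcal T(P)=\bigotimes_\lambda\partial\mathcal T(P_\lambda)$. A factor of type 1 or 2 has nontrivial centre. All other factors are simple, and minimal tensor products of simple unital algebras are simple. If one of these simple factors has type 3 or 5, the product is purely infinite [Rø, Theorem 4.1.10]. If all have type 4, the product has a tracial state. $\square$

## 7. Proof of Theorem C

Let $\mathcal D\subset\ell^\infty(A)$ be the closed span of the functions $1_{gP}$, $g\in A$. By Corollary 3.2 it is a C\*-algebra. For a quasi-lattice ordered group, $\mathcal T(P)$ is the full corner $1_P(\mathcal D\rtimes_rA)1_P$ [Li1]. So $\mathcal D\rtimes_rA$ is exact by Theorem A.

The groupoid $A\ltimes\operatorname{Spec}\mathcal D$ is second countable and ample. It is inner amenable, being a transformation groupoid of a discrete group. For such groupoids, exactness of the reduced C\*-algebra implies strong amenability at infinity [AD], which implies injectivity of the Baum–Connes assembly map [Bö]. By [CEO1], this means that
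$$K_0^{\rm top}(A;\mathcal D)\to K_0(\mathcal D\rtimes_rA)\quad\text{is injective.}\tag{10}$$

We compute the left side by the method of Cuntz, Echterhoff and Li [CEL]. The equivariant homomorphism
$$c_0(A)\to\mathcal K(\ell^2A)\otimes\mathcal D,\qquad\delta_g\mapsto e_{gg}\otimes1_{gP},$$
defines a class $\psi\in KK^A(c_0(A),\mathcal D)$.

Let $H\le A$ be finite. Exhaust $A$ by finite $H$-invariant sets $F$ closed under existing joins. The algebra spanned by $\{1_{gP}:g\in F\}$ has minimal projections $p_g$, $g\in F$, which $H$ permutes freely, and
$$1_{gP}=\sum_{h\in F,\ h\ge g}p_h.$$
At this finite stage, the map induced by $\psi$ on $K_0$ of crossed products by $H$ is an endomorphism of $\mathbb Z[H\backslash F]$. It is unitriangular with respect to $\ell$, and the $K_1$-groups vanish. Passing to the limit, $\psi$ induces an isomorphism on the K-theory of crossed products by every finite subgroup.

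By the going-down principle [CEO2], $\psi$ therefore induces an isomorphism
$$\mathbb Z=K_0^{\rm top}(A;c_0(A))\to K_0^{\rm top}(A;\mathcal D).$$
By naturality of assembly, the generator maps to $[1_P]$ under (10). So $[1]$ has infinite order in $K_0(\mathcal T(P))$.

Now suppose $S$ has type 3, so that $\partial\mathcal T(P)=\mathcal T(P)/\mathcal K$. A subset $X\subset S$ has a common multiple exactly when it is spherical, and its least common multiple is then $\Delta_X$. Thus the rank-one projection onto $\delta_1$ is
$$\prod_{s\in S}(1-V_sV_s^*)=\sum_{X\text{ spherical}}(-1)^{|X|}V_{\Delta_X}V_{\Delta_X}^*,$$
and its class is $\chi[1]$. This class generates the kernel of $K_0(\mathcal T(P))\to K_0(\mathcal T(P)/\mathcal K)$, which proves the theorem. $\square$
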